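# Classification of return probabilities on a locally compact group

Claude

*Autonomous unpublished manuscript*

**Résumé.** Nous déterminons tous les groupes localement compacts, compactement engendrés, unimodulaires ou non, dont la probabilité de retour décroît polynomialement, et nous calculons l'exposant. Sur les autres groupes, elle est $O(\exp(-cn^{1/3}))$ en l'absence de quotient totalement discontinu à croissance intermédiaire.

**Abstract.** We determine all compactly generated locally compact groups, unimodular or not, on which a symmetric random walk has polynomially decaying return probability. They are the groups having a closed normal subgroup that one element contracts into a compact set, with quotient of polynomial growth. We compute the exponent of decay. On any other group the decay is faster than every power, and it is $O(\exp(-cn^{1/3}))$ unless the group has a totally disconnected quotient of intermediate growth.

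## 1. Introduction

Let $G$ be a second countable, compactly generated, locally compact group. When $G$ is unimodular, the decay of the return probability is an invariant of $G$ (Pittet and Saloff-Coste [15], Gretete [9]), and it is polynomial exactly when the growth is polynomial. Gretete asks how the algebraic structure of $G$ governs this decay. Without unimodularity, growth no longer decides: the affine group of the line has exponential growth and return probability of order $n^{-3/2}$. For amenable connected Lie groups, Varopoulos [19] proved that the decay is either polynomial or of type $\exp(-n^{1/3})$, according to the position of the roots, and he related the exponent to Brownian motion in a cone. Amenable $p$-adic groups were studied by Mustapha [14], and large classes of unimodular solvable groups by Tessera [16].

We solve the problem of polynomial decay with no assumption of unimodularity, connectedness, linearity or solvability. Say that $G$ is of **class NC** if there are a closed normal subgroup $N$ and an element $t\in G$ such that:

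- $G/N$ has polynomial growth;
- $t$ *compacts* $N$: some compact set $\Omega\subset N$ contains $t^kFt^{-k}$, for every compact $F\subset N$ and all large $k$.

Theorem 1 states that the decay is polynomial exactly on this class. It gives the exponent, and it extends the upper bound in Varopoulos's alternative to every group with no totally disconnected quotient of intermediate growth.

A general group has no roots, and the main work is to find a substitute. We use a counting form of the Mautner phenomenon, the path-pushing method of Bieri, Neumann and Strebel [5], and a volume argument along the lower central series. The probabilistic use of cones is due to Varopoulos, and compactions come from [6].

## 2. Notation

The letters $c,C$ denote positive constants, and $[x,y]=xyx^{-1}y^{-1}$. We write tdlc for "totally disconnected locally compact". A group is *locally elliptic* if each compact subset lies in a compact subgroup.

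### 2.1. The return probability

We fix a symmetric probability measure $\mu$ on $G$ with a continuous, compactly supported density. We assume that the set where the density is positive contains $e$ and generates $G$. Let $S$ be the support of $\mu$, $|g|$ the associated word length, and $\gamma(r)$ the Haar measure of $S^r$. For the walk $Z_n=X_1\cdots X_n$ with steps of law $\mu$ and a compact neighbourhood $K$ of $e$, put
$$\phi(n)=\mathbb P(Z_n\in K).$$
For large $b$, the density of $\mu^{*b}$ is bounded below on any given compact set. So the choice of $K$ matters only up to constants and bounded shifts of time.

Call the walk *thick* if $\phi(n)\le Ce^{-cn^{1/3}}$. Our assumptions on $\mu$ pass to quotients, and a walk is thick whenever its image in some quotient is.

**Lemma 1.** *(a) For every unitary representation $\pi$ and every vector $f$,*
$$\|\pi(g)f-f\|^2\le C|g|^2\big(\|f\|^2-\|\pi(\mu)f\|^2\big).$$
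*(b) If $G$ is unimodular, then $\phi(n)\le C/\gamma(r)+Ce^{-cn/r^2}$ for all $n,r\ge1$.*

**Proof (compare [9, 12]).** (a) The bracket equals $\frac12\int\|\pi(x)f-f\|^2\,d\mu^{*2}(x)$. By the triangle inequality it controls the same integral against $\mu^{*2b}$, hence against Haar measure on $S^2$. For $s\in S$, average
$$\|\pi(s)f-f\|\le\|\pi(sx)f-f\|+\|\pi(x)f-f\|$$
over $x\in S$. Then sum along a word for $g$.

(b) Let $u_n$ be the squared $L^2$ norm of the density of $\mu^{*n}$. Averaging (a) over $g\in S^r$ gives $u_n\le 2/\gamma(r)+Cr^2(u_n-u_{n+1})$. Iterate this and use $\phi(n)\le Cu_{\lfloor n/2\rfloor}$. □

### 2.2. Results used

All groups are second countable. In (A) and (B) they are compactly generated.

**(A)** On a non-amenable group, $\phi$ decays exponentially [4].

**(B)** A group of polynomial growth has $\gamma(r)\asymp r^D$ for an integer $D$, and the density of $\mu^{*n}$ at $g$ is at most $Cn^{-D/2}e^{-c|g|^2/n}$ [11, 12, 13].

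A group has polynomial growth if it has a finite series of closed normal subgroups in which each factor is compact, or a vector group on which the group acts isometrically, or discrete, finitely generated and central [11, 13].

A tdlc group with $\gamma(r)\le r^C$ for infinitely many $r$ has polynomial growth [17]. It then has a compact open normal subgroup with virtually nilpotent quotient [10, 13, 18].

**(C)** In a tdlc group put $\operatorname{con}(g)=\{x:g^kxg^{-k}\to e\}$. A quotient map sends $\operatorname{con}(g)$ onto the contraction group of the image of $g$. If all contraction groups are trivial, the group is unimodular [3].

**(D)** An almost connected group has a largest compact normal subgroup, and the quotient is a Lie group. Every compact subgroup lies in a maximal one, and the maximal ones are conjugate under the identity component (Gleason, Yamabe, Iwasawa).

**(E)** Let $B$ be a non-degenerate Brownian motion in $\mathbb R^k$, started inside an open convex cone $\mathcal C$, and let $\tau$ be its exit time. There is $p=p(\mathcal C)\geq 0$ such that, for each non-empty open $O\subset\mathcal C$,
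$$\mathbb P(\tau>\lambda^2,\ B_{\lambda^2}\in\lambda O)\asymp\lambda^{-p}\qquad(\lambda\to\infty)$$
[1]. When the covariance is the identity and $k\ge2$, the number $p(p+k-2)$ is the first Dirichlet eigenvalue of the spherical section of $\mathcal C$. The whole space has $p=0$ and a half-space has $p=1$. The exponent is continuous under monotone approximation of $\mathcal C$ by convex cones.

**(F)** Suppose that $t$ compacts $N$. The elements $x\in N$ for which $(t^{-k}xt^k)_{k\ge0}$ is bounded form a compact subgroup $\Omega_\infty$. For $F$ compact, $t^kFt^{-k}$ eventually lies in any neighbourhood of $\Omega_\infty$ [6, §6].

Hence $N/N^\circ$ is locally elliptic. Also $N$ is amenable: if $U=\Omega_\infty U$ is a compact neighbourhood of $e$ in $N$, then $t^{-k}Ut^k$ is a Følner sequence.

## 3. A property of contraction groups

**Proposition 1.** *Let $G$ be tdlc and suppose that the walk is not thick. Let $T$ be the closed normal subgroup generated by all contraction groups. Then $G/T$ is unimodular, and $VT$ is locally elliptic for every compact open subgroup $V$.*

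**Proof.** Unimodularity follows from (C).

*Step 1: almost invariant measures on small orbits.* Let $\pi$ be the representation on $\ell^2(G/V)$. Put $f_n=\pi(\mu)^n\delta_V$ and
$$u_n=\|f_n\|^2=\mathbb P(Z_{2n}\in V)=e^{-\ell}.$$
Since the walk is not thick, we may let $n\to\infty$ along a sequence on which $(\ell+1)^3/n\to0$.

The sequence $(u_n)$ is log-convex and $u_0=1$, so $u_{n+1}/u_n\ge 1-\ell/n$. Lemma 1(a) gives
$$\|\pi(g)f_n-f_n\|\le C|g|\sqrt{\ell/n}\,\|f_n\|.$$
Let $f$ be the average of $f_n$ under $V$, and put $h=(f-u_n/8)_+$. Since $\sum f=1$, the support of $h$ has at most $8e^\ell$ points, and $\|h\|^2\ge\|f\|^2-u_n/4\ge u_n/2$ for large $n$. The $V$-invariant probability $\nu=h^2/\|h\|^2$ therefore satisfies
$$\log|Vy|\le\ell+3\quad(y\in\operatorname{supp}\nu),\qquad(\ell+4)\,\|g\nu-\nu\|_1\to0\quad(g\in G).\tag{1}$$

*Step 2: if $x\in\operatorname{con}(g)$, then $\nu\{y:xy\notin Vy\}\to0$.* Put
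$$U=\bigcap_{j\ge0}g^{-j}Vg^j,\qquad U_k=g^{-k}Ug^k.$$
Fix $k\ge0$ with $x\in U_k$. The group $U$ is open in the compact group $U_k$. Let $I$ be its index.

Set $\theta(y)=\min(\log|Uy|,\ell+4)$. Since $|Ug^ky|=|U_ky|$, we have $\theta(g^ky)\ge\theta(y)$ for every $y$.

Every $U$-orbit in $U_ky$ has at least $|U_ky|/I$ points. So if $y\in\operatorname{supp}\nu$ and $U_ky\ne Uy$, then $\theta(g^ky)-\theta(y)\ge1/I$. Integrating against $\nu$ and using (1),
$$\nu\{y:U_ky\ne Uy\}\le I(\ell+4)\|g^k\nu-\nu\|_1\longrightarrow0.$$
As $U\subset V$, the claim follows.

*Step 3: conclusion.* Let $F$ be a finite set of elements, each lying in some contraction group. The set $VFV$ is a finite union of cosets $Vx'$, where each $x'$ is a $V$-conjugate of an element of $F$. Each $x'$ again lies in a contraction group.

By Step 2 there is a point $y$ with $x'y\in Vy$ for all these $x'$. Then $\langle V,F\rangle$ preserves the finite set $Vy$, so it is a compact open subgroup. The directed union of these subgroups is open, hence closed, and it equals $VT$. □

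Call $G$ **tame** if it is amenable, $G/G^\circ$ has an open normal locally elliptic subgroup, and all discrete quotients of $G$ are virtually nilpotent.

**Proposition 2.** *The group $G$ is tame in each of the following cases:*

*(i) the walk is not thick and $G$ has no tdlc quotient of intermediate growth;*

*(ii) $G$ is of class NC.*

**Proof.** Let $V$ be a compact open subgroup of $\bar G=G/G^\circ$.

In case (i), $G$ is amenable by (A). By Lemma 1(b) with $r\asymp n^{1/3}$, no unimodular quotient has exponential growth. So every unimodular tdlc quotient has polynomial growth. This applies to the discrete quotients, and to $\bar G/T$ with $T$ as in Proposition 1.

In case (ii), $G$ is amenable by (F). The image of $N$ in a discrete quotient is finite, so such a quotient has polynomial growth. Let $T$ be the closure of the image of $N$ in $\bar G$. By (F), the $V$-conjugates of the image of a compact subset of $N$ generate a relatively compact group, which $V$ normalizes. Hence $VT$ is locally elliptic.

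In both cases (B) provides a compact open normal subgroup of $\bar G/T$. Its preimage has a subgroup of finite index inside $VT$, so it is locally elliptic. □

## 4. The cone of a tame group

In this section $G$ is tame. Dividing by the largest compact normal subgroup of $G^\circ$ affects neither the decay of $\phi$ nor membership in NC. We therefore assume that $G^\circ$ is a Lie group with no non-trivial compact normal subgroup. Its nilradical $N_0$ is then simply connected. The Lie algebras are denoted $\mathfrak g$ and $\mathfrak n$.

### 4.1. Weights and singular characters

**Lemma 2.** *There are a closed normal locally elliptic tdlc subgroup $R$ and an open normal subgroup $G_1$ of finite index such that:*

*(a) $G^\circ\times R$ is open in $G_1$, and $Q=G_1/(G^\circ\times R)$ is torsion-free nilpotent;*

*(b) on each composition factor of $\mathfrak g$, the group $G_1$ acts by similarities of ratio $e^{\chi}$, for some $\chi\in\operatorname{Hom}(G_1,\mathbb R)$.*

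*These characters $\chi$ are called the weights. Those of $\mathfrak g/\mathfrak n$ are zero.*

**Proof.** Let $H$ be the preimage of an open normal locally elliptic subgroup of $G/G^\circ$. It is a directed union of open almost connected subgroups $H'$.

The largest compact normal subgroup $W(H')$ meets $G^\circ$ trivially, so it centralizes $G^\circ$. Conversely, by (D), a compact subgroup of $H'$ that centralizes $G^\circ$ lies in every maximal compact subgroup, hence in $W(H')$.

Thus the union $R$ of the compact subgroups of $H$ centralizing $G^\circ$ satisfies $R\cap H'=W(H')$. It is a closed normal locally elliptic tdlc subgroup, and $G^\circ\times R$ is open. Tameness gives (a).

For (b), choose $G_1$ so as to maximize the number of composition factors. Each factor is then strongly irreducible, and by amenability its projective space carries an invariant probability. Furstenberg's lemma [8] says that an invariant probability of an unbounded projective group is carried by two proper subspaces, which strong irreducibility excludes. So the projective action is relatively compact, and (b) follows.

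Finally, let $\mathfrak r$ be the radical. The algebra $\mathfrak g/\mathfrak r$ is compact semisimple. The group $\operatorname{Aut}(\mathfrak r)$ acts on $\mathfrak r/\mathfrak n$ through a finite group, because derivations of $\mathfrak r$ take values in $\mathfrak n$. □

Let $\mathcal X=\operatorname{Hom}(G_1,\mathbb R)$, and let $\alpha:G_1\to\mathcal X^*$ be the evaluation map. Fix a transversal for $G_1$ containing $e$. For $g\in G_1$ and $a$ in the transversal, put $\alpha(ga)=\alpha(g)$. This extends every character to a function on $G$.

The process $\alpha(Z_k)$ has bounded increments and is driven by the finite Markov chain $G_1Z_k$. By symmetry it has no drift, so it is a martingale up to a bounded term. Since $S$ generates $G$, it satisfies Donsker's theorem with a non-degenerate covariance. Exponents of cones in $\mathcal X^*$ always refer to this covariance.

Put $\Gamma=G_1/G^\circ$, and regard $R$ as an open subgroup of $\Gamma$. Let $\beta:\Gamma\to\mathbb Z^d$ be the map onto the largest free abelian quotient of $Q$, and let $A=\ker\beta$. Fix a compact open symmetric generating set $\Sigma\ni e$ of $\Gamma$. A *path* is a sequence $(g_i)$ with $g_i^{-1}g_{i+1}\in\Sigma$, and its *trace* is $(\beta(g_i))$. A unit vector $u\in\mathbb R^d$ defines the character $\chi_u=\langle u,\beta(\cdot)\rangle$.

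Call $u$ **regular** if there are $c,C>0$ such that the following holds for all $u'$ near $u$:

> Any $s,s'\in\Sigma$ with $\chi_{u'}(s)\le0$ and $\chi_{u'}(s')\le0$ are joined by a path of length at most $C$ whose interior vertices satisfy $\chi_{u'}\le-c$.

Otherwise $u$ and $\chi_u$ are **singular**. This is a form of the criterion of [5]. The singular vectors form a closed set.

**Lemma 3.** *Suppose that, for some $r$, every element of $A$ is joined to $e$ by a path on which $\chi_u\le r$. Then $u$ is regular.*

**Proof.** Choose $s_0\in\Sigma$ with $\chi_u(s_0)<0$. Go from $s$ to $ss_0^k$ by steps $s_0$, then to $s's_0^k$, and then to $s'$ by steps $s_0^{-1}$.

For the middle part, write $(ss_0^k)^{-1}s's_0^k=zs^{-1}s'$ with $z\in A$, and use the hypothesis. For a fixed large $k$, this part lies in $\{\chi_u\le-1\}$.

The elements $z$ lie in finitely many cosets of a compact open subgroup contained in $A\cap\Sigma$, so the lengths can be bounded. The same paths work for $u'$ near $u$. □

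Let $\mathcal W\subset\mathcal X\setminus\{0\}$ be the compact set formed by the non-zero weights and the singular characters. Define the open convex cone
$$\mathcal C=\{v\in\mathcal X^*:\chi(v)<0\text{ for all }\chi\in\mathcal W\}.$$

### 4.2. The cost of leaving the cone

**Proposition 3.** *For each $\chi\in\mathcal W$ there are $c,C$ such that, for all $n,\ell\ge1$,*
$$\mathbb P\Big(Z_n\in K,\ \max_{k\le n}\chi(Z_k)\ge\ell\Big)\le Cn\,e^{-c\ell}.$$

**Proof.** *The case of a weight.* Fix $a,b,g\in G$. If $x,x'\in N_0$ both satisfy $xg\in S$ and $axgb\in K$, then $x'x^{-1}\in S^2\cap a^{-1}KK^{-1}a$. In exponential coordinates, $x'x^{-1}$ lies in
$$\{Y\in\mathfrak n:|Y|\le C,\ |\operatorname{Ad}(a)Y|\le C\}.$$
This set has volume at most $C/\|\operatorname{Ad}(a)|_{\mathfrak n}\|\le Ce^{-\chi(a)}$. Integration over the cosets of $N_0$ gives $\mathbb P(aX_1b\in K)\le Ce^{-\chi(a)}$. Now condition on all steps except $X_{k+1}$, take $a=Z_k$, and sum over $k$.

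*The case of a singular character.* We work in $G/G^\circ$, where $A$ is normal. Let $C_0$ bound the change of $\chi$ in one step of the walk. A sequence with steps in $S$ stays within bounded distance of a path in $\Gamma$. So Lemma 3 gives $z\in A$ such that:

$(\ast)$ For each $a$ in the transversal, every sequence with steps in $S$ from $a$ to $za$ visits $\{\chi>C_0\}$.

Choose $b$ and $\delta\in(0,1)$ such that, for all these $a$,
$$\mu^{*b}\ge\tfrac\delta2(\delta_e+\delta_{a^{-1}za})*\mu .$$
Take $M$ large in terms of $b$, $C_0$ and $K$. Let $\sigma_j$ be the first time that $\chi(Z_k)\ge jM$. The blocks of $b$ steps following the times $\sigma_j$ are disjoint. Put $z_j=a^{-1}za$, where $Z_{\sigma_j}\in G_1a$.

Sample the product of the $j$-th block as follows. With probability $\delta$, mark the block and take the product $z_j^{\varepsilon_j}\eta_j$, where $\eta_j$ has law $\mu$ and $\varepsilon_j$ is a fair bit. Otherwise use the remaining part of $\mu^{*b}$.

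Condition on everything except the bits. Changing a bit multiplies later positions on the left by an element of $A$. It therefore changes neither the values of $\chi$, nor the times $\sigma_j$, nor the elements $z_j$.

Let $J=\lfloor\ell/M\rfloor$. On the event in the statement, the first $J$ blocks end by time $n$. Fix also the bits of later blocks. We claim that at most one choice of the remaining bits gives $Z_n\in K$.

Suppose that two choices do, with endpoints $y,y'$. Let $j$ be the last block where they differ, and let $x,x'$ be the two positions at time $\sigma_j$. Then
$$r:=y'y^{-1}=x'z_j^{\pm1}x^{-1}\in A\cap KK^{-1}.$$
Go from $x'$ back to $e$ along one trajectory, from $e$ to $r$ in boundedly many steps, and from $r$ to $rx=x'z_j^{\pm1}$ along the translate of the other trajectory. Throughout, $\chi\le jM+C_0$.

Write $x'=ga$ with $g\in G_1$, so that $\chi(g)\ge jM$. Translation by $g^{-1}$ joins $a$ to $z^{\pm1}a$ inside $\{\chi\le C_0\}$. This contradicts $(\ast)$, after translating by $z$ and reversing if the sign is negative.

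The probability is thus at most $\mathbb E\,2^{-\#\{j\le J\text{ marked}\}}=(1-\delta/2)^J$. □

### 4.3. Paths that stay in the cone

**Proposition 4.** *Let $\mathcal D\subset\mathbb R^d$ be a closed convex cone with non-empty interior. Assume that $\langle u,y\rangle<0$ for all singular $u$ and all $y\in\mathcal D\setminus\{0\}$. Then for every $\rho$, the elements of $R$ joined to $e$ by a path with trace within distance $\rho$ of $\mathcal D$ form a relatively compact set.*

The proof needs a lemma. Let $A_j\subset\Gamma$ be the preimage of the set of elements of $Q$ having a positive power in the $j$-th term of the lower central series. Thus $A_2=A$, the group $A_j/A_{j+1}$ is free abelian and central in $\Gamma/A_{j+1}$, and $A_j=R$ for large $j$.

**Lemma 4.** *Let $j\ge2$. Suppose that there are a finite set $\Pi\subset\Gamma$, with $\beta(\Pi)$ spanning $\mathbb R^d$, and a compactly generated open subgroup $\Lambda\le A_j$ with the following property. For every compact $F\subset A_j$, all sufficiently long positive words $\omega$ in $\Pi$ satisfy $\omega F\omega^{-1}\subset\Lambda$.*

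*Then every compactly generated open subgroup of $A_j$ has compact intersection with $R$.*

**Proof.** We use descending induction on $j$. If $A_j=R$, the assertion is local ellipticity.

Given a compact $F\subset A_j$, the conjugates of $\Lambda\cup F$ by all positive words, including the empty word, generate a compactly generated group. We may therefore enlarge $\Lambda$ so that it contains any prescribed compact set and satisfies $\omega\Lambda\omega^{-1}\subset\Lambda$ for positive $\omega$. It suffices to show that $\Lambda\cap R$ is then compact.

*Step 1: commutators of positive words.* Let $\psi:A_j\to(A_j/A_{j+1})\otimes\mathbb R$ be the projection. It is invariant under conjugation by $\Gamma$.

The image of $\Pi$ generates a subgroup $Q_0$ of finite index in $Q$. So the target of $\psi$ is spanned by the $\psi([b,a])$, with $a\in\Pi$ and $b$ in the $(j-1)$-th term of the lower central series of $Q_0$. As $Q_0$ is nilpotent, Ore's condition gives $b=xy^{-1}$ for positive words $x,y$. In $Q$ we have $[x,y]=[b,y]$ and $[xa,ya]=[b,ya]$, so
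$$\psi([b,a])=\psi([xa,ya])-\psi([x,y]).$$
Hence there are positive words $x_i,y_i$ $(1\le i\le q)$ such that $\lambda_i=[x_i,y_i]\in A_j$ and the $\psi(\lambda_i)$ form a basis. We use this basis for coordinates, and we enlarge $\Lambda$ to contain the $\lambda_i$.

Let $\Theta\ni e$ be a compact open symmetric generating set of $\Lambda$. In the rest of this proof, paths have steps in $\Theta$ and traces are taken with $\psi$. Let $\Lambda_h$ be the set of elements of $A_{j+1}$ joined to $e$ by a path with trace in $[-h,h]^q$. It is an open subgroup, compactly generated by Schreier's argument, and $\bigcup_h\Lambda_h=\Lambda\cap A_{j+1}$.

Conjugation by a letter of $\Pi$ replaces each step by a path of bounded length with the same value of $\psi$. So conjugation by a positive word of length $k$ turns a path into one whose trace lies within $Ck$ of the original trace.

*Step 2: shrinking traces.* Fix $i$, write $x=x_i$ and $y=y_i$, and put
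$$w=x^ny^ny^nx^n,\qquad w_+=x^ny^nx^ny^n,\qquad w_-=y^nx^ny^nx^n .$$
One passes from $w$ to $w_\pm$ by $n^2$ exchanges of adjacent $x$ and $y$. Thus $\zeta_\pm=ww_\pm^{-1}$ is a product of $n^2$ elements $\omega\lambda_i^{\mp1}\omega^{-1}$, with $\omega$ positive of length $O(n)$. It is represented by a path whose trace lies within $Cn$ of the segment from $0$ to $\mp n^2\psi(\lambda_i)$.

Take a path from $e$ to $g\in\Lambda\cap A_{j+1}$. Replace each step $\theta$ by
$$w\theta w^{-1}=\zeta_\pm\,(w_\pm\theta w_\pm^{-1})\,\zeta_\pm^{-1},$$
using the sign of the $i$-th coordinate at the start of the step, and $+$ if that coordinate is zero. Cancel adjacent factors $\zeta_\pm^{-1}\zeta_\pm$. The remaining factors $\zeta_\pm^{\pm1}$ occur at the two ends and at changes of sign, where the original $i$-th coordinate is bounded.

We obtain a path from $e$ to $wgw^{-1}$. A bound $h$ on the $i$-th coordinate becomes $\max(h-n^2,n^2)+Cn$, and the bounds on the other coordinates increase by at most $Cn$.

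Do this for $i=1,\dots,q$ in turn. The result is a positive word $\omega_n$ of length $O(n)$ such that, for every $h$,
$$\omega_n\Lambda_h\omega_n^{-1}\subset\Lambda_{\max(h-n^2,\,n^2)+Cn}.\tag{2}$$

*Step 3: the induction hypothesis.* Fix a large $n$. By (2), each letter of $\omega_n\Pi$ conjugates $\Lambda_h$ into $\Lambda_{\max(h-1,2n^2)}$. The set $\beta(\omega_n\Pi)$ still spans, because $\beta(\omega_n)$ is a non-negative combination of $\beta(\Pi)$.

So the hypothesis holds for $A_{j+1}$, with $\omega_n\Pi$ and $\Lambda_{2n^2}$. By induction each $\Lambda_h\cap R$ is compact. Let $m(h)$ be its Haar measure in $R$.

*Step 4: volumes.* Let $C_0\geq1$ bound the coordinates of $\psi(\Theta)$. For large $h$, the group $\Lambda_h$ contains a compact set that normally generates $\Lambda\cap A_{j+1}$ in $\Lambda$, and these two groups have the same image in $Q$.

If $\Lambda_{h+C_0}=\Lambda_h$ for one such $h$, then $\Theta$ normalizes $\Lambda_h$. Hence $\Lambda\cap A_{j+1}=\Lambda_h$, and we are done.

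Otherwise $m(h+C_0)\ge2m(h)$ for all large $h$. Conjugation by $\omega_n$ changes Haar measure on $R$ by a factor between $e^{-Cn}$ and $e^{Cn}$. So (2) gives
$$m(h)\le e^{Cn}\,m(h-n^2/2)$$
for $n$ large and then $h$ large. This contradicts the doubling. □

**Proof of Proposition 4.** We may take $\rho$ large. The unit vectors $u$ with $\langle u,y\rangle\ge0$ for some $y\in\mathcal D\setminus\{0\}$ form a compact set of regular vectors. Fix constants $c,C$ of regularity valid on this set.

Let $\mathcal D_\lambda=\{y\in\mathcal D:|y|\le\lambda\}$. For $x$ within distance $\rho$ of $\mathcal D$, let $\Psi(x)$ be the least $\lambda\ge0$ with $\operatorname{dist}(x,\mathcal D_\lambda)\le\rho$.

Consider a path from $e$ to an element of $A$, with trace within $\rho$ of $\mathcal D$. Suppose that the maximum $\lambda$ of $\Psi\circ\beta$ on the path is positive, and is attained at the vertex $g$. Then $\beta(g)=y+\rho u$, where $y\neq0$ is the nearest point of $\mathcal D_\lambda$ and $u$ is an outer unit normal at $y$. Since $0\in\mathcal D_\lambda$, we have $\langle u,y\rangle\ge0$.

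By convexity, the two neighbours $gs,gs'$ of $g$ on the path satisfy $\chi_u(s),\chi_u(s')\le0$. Replace $g$ by the detour given by regularity. Each new vertex has trace $\beta(g)+\xi$, with $|\xi|\le C'$ and $\langle u,\xi\rangle\le-c$. For $\rho$ large,
$$|\rho u+\xi|^2\le\rho^2-2c\rho+C'^2<\rho^2,$$
so $\Psi<\lambda$ at all new vertices.

Only finitely many values of $\Psi$ can occur, so the process terminates. The final trace lies in the ball of radius $\rho$. By Schreier's argument, the endpoints of such paths lie in one compactly generated open subgroup $\Lambda\le A$.

Choose a finite $\Pi$ such that $\beta(\Pi)$ spans and lies in the interior of $\mathcal D$. Increase $\rho$ if necessary, so that positive words in $\Pi$ are represented by paths with trace within $\rho$ of $\mathcal D$. For compact $F\subset A$ and long positive $\omega$, the elements of $\omega F\omega^{-1}$ are also endpoints of such paths, so they lie in $\Lambda$. Lemma 4 shows that $\Lambda\cap R$ is compact. □

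### 4.4. The cone and the class NC

Suppose that $\mathcal C\ne\emptyset$. Choose $t\in G_1$ with $\alpha(t)\in\mathcal C$, such that distinct weights take distinct values at $t$. Let $\mathfrak g_\chi$ be the spectral subspace of $\operatorname{Ad}t$ for the eigenvalues of modulus $e^{\chi(t)}$.

Then $\mathfrak e=\bigoplus_{\chi\ne0}\mathfrak g_\chi$ is an ideal contained in $\mathfrak n$, and $\mathfrak g_0$ is a subalgebra normalizing each $\mathfrak g_\chi$. Put $E=\exp\mathfrak e$. Let $L$ be the Lie group $G_1/R$, so that $L^\circ=G^\circ$ and $L/L^\circ=Q$.

**Proposition 5.** *If $\mathcal C\ne\emptyset$, then $G$ is of class NC with $N=E\times R$. Moreover $L=E\rtimes M$ for a closed subgroup $M$ that preserves every $\mathfrak g_\chi$.*

**Proof.** *Step 1: invariant subspaces.* Let $H\le L$ be closed, with $t\in H$ and $H/H^\circ$ nilpotent. Let $\mathfrak v$ be an $H^\circ$-invariant sum of some of the $\mathfrak g_\chi$. We claim that $\mathfrak v$ is $H$-invariant.

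Let $H'$ be its stabilizer in $H$, and let $z\in H$ normalize $H'$. The element $ztz^{-1}$ preserves $\mathfrak v$, and each weight takes the same value on it as on $t$. By Lemma 2(b), the two elements have the same eigenvalue moduli on $\mathfrak v$. Hence $\mathfrak v\subset\operatorname{Ad}(z)\mathfrak v$, and $z\in H'$. A nilpotent group has no proper self-normalizing subgroup, so $H'=H$.

*Step 2: the class NC.* Step 1 shows that $\mathfrak e$ is $G_1$-invariant. It is the smallest $G_1$-submodule whose quotient has only zero weights, so it is $G$-invariant. Thus $N=E\times R$ is closed and normal.

The element $t$ contracts $E$. It compacts $R$ by Proposition 4, applied to the projection of a small polyhedral cone around $\alpha(t)$. (If $\mathcal W=\emptyset$, take $\mathcal D=\mathbb R^d$.)

All weights of $L/E$ vanish, and $L^\circ/N_0$ is the product of a compact group and a vector group. So the series $N_0/E\le L^\circ/E\le L/E$ refines to one as in (B), and $G/N$ has polynomial growth.

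*Step 3: a complement in $L^\circ$.* Let $M^\circ$ be the analytic subgroup with Lie algebra $\mathfrak g_0$. It covers $L^\circ/E$, with kernel $M^\circ\cap E$. Monodromy followed by the logarithm gives a $t$-equivariant linear map
$$\pi_1(L^\circ/E)\otimes\mathbb R\longrightarrow\mathfrak e.$$
The left side is the centre of the Lie algebra of a maximal compact subgroup of $L^\circ/E$. Some $tg$ with $g\in L^\circ$ normalizes that subgroup, and it acts on $\pi_1$ as $t$ does. So the eigenvalues of $t$ have modulus $1$ on the left and modulus less than $1$ on the right. The map is therefore zero, and $L^\circ=E\rtimes M^\circ$.

*Step 4: extending the complement.* Since $1-\operatorname{Ad}t$ is invertible on $\mathfrak e$, induction on the nilpotency class shows that $E$ acts simply transitively on $tE$ by conjugation.

Put $L_0=\langle t\rangle L^\circ$ and $M_0=\langle t\rangle M^\circ$. If $x\in M_0\cap E$, then $[t,x]\in M^\circ\cap E$, so $x=e$. Thus $M_0$ is a closed complement to $E$ in $L_0$. Every closed complement is $E$-conjugate to one containing $t$. Such a complement has Lie algebra $\mathfrak g_0$, so it equals $M_0$.

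As $Q$ is nilpotent, there is a series $L_0\lhd L_1\lhd\dots\lhd L_k=L$. Suppose that all closed complements in $L_i$ are $E$-conjugate to $M_i\ni t$. Let $M_{i+1}$ be the normalizer of $M_i$ in $L_{i+1}$. The Frattini argument gives $L_{i+1}=EM_{i+1}$. The group $M_{i+1}\cap E$ centralizes $t$, so it is trivial. Any closed complement in $L_{i+1}$ normalizes its intersection with $L_i$, so it is $E$-conjugate to $M_{i+1}$.

Take $M=M_k$ and apply Step 1 with $H=M$. □

**Proposition 6.** *If $G$ is of class NC, then $\mathcal C\ne\emptyset$.*

**Proof.** Let $N$, $t$ and $\Omega$ be as in the definition. After taking a power, $t\in G_1$. We show that $\alpha(t)\in\mathcal C$.

*Singular characters.* Suppose that $\chi_u(t)\ge0$. By (F), the image $N'$ of $N\cap G_1$ in $\Gamma$ lies in $A$. By (B), $\Gamma/\overline{N'}$ is compact-by-(finitely generated virtually nilpotent). So $A=N'\Lambda$ for a compactly generated open subgroup $\Lambda\le A$.

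Elements of $\Lambda$ are reached by paths with uniformly bounded trace. Elements of $N'$ have the form $t^{-k}\omega t^k$, with $k\geq0$ and $\omega$ in a fixed compact set, so they are reached by paths on which $\chi_u\le C$. By Lemma 3, $u$ is regular.

*Weights.* Put $E'=(N\cap N_0)^\circ$. As $t$ compacts $E'$, every weight of $\operatorname{Lie}(E')$ is negative at $t$. It remains to show that the weights of $N_0/E'$ vanish.

The Lie algebra of $N^\circ/E'$ embeds in $\mathfrak g/\mathfrak n$, so $t$ preserves the Haar measure of $N^\circ/E'$. Since $t$ also compacts this group, it is compact.

Let $W\le R$ be compact open, and put $J=N\cap(G^\circ\times W)$. The locally elliptic tdlc group $J/N^\circ$ maps properly onto a normal subgroup of the connected Lie group $G^\circ/N^\circ$. That subgroup is discrete, hence central and finitely generated, hence finite. Thus $J/E'$ is compact. Consequently, for a compact neighbourhood $K\subset G^\circ\times W$ of $e$, the set $KN\cap N_0$ is bounded modulo $E'$.

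Suppose that some $g\in G_1$ acts on a composition factor of $N_0/E'$ as a similarity of ratio at least $3$. Take $x$ with large image in this factor. The $2^k$ products
$$\prod_{i<k}g^ix^{\varepsilon_i}g^{-i},\qquad\varepsilon_i\in\{0,1\},$$
have length $O(k)$, and the quotient of any two distinct ones lies outside $KN$. This contradicts the polynomial growth of $G/N$. □

## 5. Classification of return probabilities

### 5.1. Survival in a cone

The next estimate is classical in nature; see [7] for sharp results with independent increments.

**Lemma 5.** *Let $\mathcal O\subset\mathcal X^*$ be an open convex cone of exponent $p$, and let $v\in\mathcal O$.*

*(a) If $r_0\asymp\log^2n$, then $\mathbb P\big(r_0v+\alpha(Z_k)\in\mathcal O\text{ for all }k\le n\big)\le n^{-p/2+o(1)}$.*

*(b) For each $\varepsilon>0$ there are $c,C$ such that*
$$\mathbb P\big(\alpha(Z_k)\in(c\sqrt k-C)v+\mathcal O\text{ for all }k\le n\big)\ge cn^{-(p+\varepsilon)/2}.$$

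**Proof.** (a) Fix $0<q<p$; if $p=0$ there is nothing to prove. Run the process $r_0v+\alpha(Z_k)$ in stages. Stage $i$ starts at a point $x$ with $r_iv-x\in\overline{\mathcal O}$ and lasts $\lceil\lambda^2r_i^2\rceil$ steps. Its displacement $\xi$ defines $r_{i+1}=\lambda r_i+C|\xi|$, which preserves the starting condition.

Survival from $x$ implies survival from $r_iv$. By (E) and Donsker's theorem, this has probability at most $C\lambda^{-p}$ once $r_0$ is large. Hölder's inequality and the moment bounds for martingales with bounded increments then give, for a fixed large $\lambda$,
$$\mathbb E\big[(r_{i+1}/r_i)^q;\ \text{stage }i\text{ is survived}\ \big|\ \text{past}\big]\le1 .$$
So $r_i^q$, set to zero after exit, is a supermartingale. Survival until time $n$ forces some stage to begin, before exit, with $r_i\ge\sqrt n/(2\lambda)$. This has probability at most $(2\lambda r_0/\sqrt n)^q$.

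(b) Fix a large $\lambda$. By (E) and Donsker's theorem, the following holds for all $r\geq r_0$, with $r_0$ a large constant. With probability at least $\lambda^{-p-\varepsilon}$, the process started in $2rv+\mathcal O$ stays in $rv+\mathcal O$ for $\lceil\lambda^2r^2\rceil$ steps and ends in $2\lambda rv+\mathcal O$. Apply this to $2r_0v+\alpha(Z_k)$, with $r=r_0\lambda^i$ for $i=0,1,2,\dots$ □

### 5.2. The main theorem

**Theorem 1.** *Let $G$ be a second countable, compactly generated, locally compact group, and let $\mu$ be as in §2.1.*

*(i) If $G$ is of class NC, then*
$$\phi(n)=n^{-D/2-p+o(1)}.$$
*Here $D$ is the growth degree of the quotient $G/N$ of Proposition 5, and $p=p(\mathcal C)$.*

*(ii) If $G$ is not of class NC, then $\phi(n)=O(n^{-a})$ for every $a>0$.*

*(iii) If $G$ is not of class NC and has no totally disconnected quotient of intermediate growth, then $\phi(n)\le Ce^{-cn^{1/3}}$.*

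*In particular, whether the decay is polynomial does not depend on $\mu$.*

**Proof of (iii).** Suppose that the walk is not thick. By Proposition 2, $G$ is tame. By Proposition 5, $\mathcal C=\emptyset$.

Since $\mathcal W$ is compact, separation gives a relation $\sum a_i\chi_i=0$, with finitely many $\chi_i\in\mathcal W$ and all $a_i>0$. If every $\chi_i(Z_k)$ stays below $\ell$ up to time $n$, then $|\chi_1(Z_k)|\le C\ell$ up to time $n$. By the central limit theorem and the Markov property, this has probability at most $Ce^{-cn/\ell^2}$. Proposition 3 now gives
$$\phi(n)\le Cne^{-c\ell}+Ce^{-cn/\ell^2}.$$
With $\ell=n^{1/3}$ we find that the walk is thick, a contradiction.

**Proof of (ii).** Suppose that $\phi(n)\ge n^{-a}$ for infinitely many $n$. A tdlc quotient of subexponential growth is unimodular. By Lemma 1(b) with $r\asymp n^{1/3}$, it satisfies $\gamma(r)\le r^C$ infinitely often, so it has polynomial growth by (B). Thus (iii) applies and gives a contradiction.

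**Proof of (i).** By Propositions 2 and 6, $G$ is tame and $\mathcal C\ne\emptyset$. We use the notation of §4, and we take $K\subset G^\circ\times R$.

*Upper bound.* Let $\mathcal O\supset\mathcal C$ be the cone defined by a finite subset of $\mathcal W$. By Proposition 3, the probability that $Z_n\in K$ while one of these characters exceeds $\log^2n$ decays faster than any power.

On the rest of the event $\{Z_n\in K\}$, the first third of the walk satisfies the condition of Lemma 5(a). So does the last third read backwards, which has the same law by symmetry. Given these two thirds, (B) applied in $G/N$ shows that the middle third produces $Z_n\in KN$ with probability at most $Cn^{-D/2}$. Hence
$$\phi(n)\le n^{-D/2-p(\mathcal O)+o(1)}.$$
Now let $\mathcal O$ decrease to $\mathcal C$.

*Lower bound.* Let $\mathcal O$ be an open polyhedral cone with $\overline{\mathcal O}\setminus\{0\}\subset\mathcal C$. Call a trajectory of length $n$ *good* if it satisfies the condition of Lemma 5(b). We claim that there is a compact set $K'$, independent of $n$, such that any two good trajectories satisfy
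$$Z_n'Z_n^{-1}\in KN\ \Longrightarrow\ Z_n'Z_n^{-1}\in K'.\tag{3}$$

Write $Z_k=g_ka_k$ and $Z_k'=g_k'a_k'$, with $a_k,a_k'$ in the transversal. The steps of $(g_k)$ and $(g_k')$ lie in a fixed compact subset of $G_1$. Under the hypothesis of (3), the element $y=Z_n'Z_n^{-1}=g_n'g_n^{-1}$ lies in $G^\circ\times R$. We bound its two coordinates.

In $\Gamma$, follow $(g_k')$ from $e$ to $g_n'=yg_n$, and then follow $(yg_k)$ backwards to $y$. The trace stays within bounded distance of the projection of $\overline{\mathcal O}$ to $\mathbb R^d$. Proposition 4 bounds the $R$-coordinate of $y$.

In $L=E\rtimes M$, write $g_{k-1}^{-1}g_k=x_km_k$ and put $h_k=m_1\cdots m_k$. Then
$$g_n=xh_n,\qquad x=\prod_{k=1}^n h_{k-1}x_kh_{k-1}^{-1}.$$
On $\mathfrak g_\chi$, the representation $e^{-\chi}\operatorname{Ad}$ of $M$ is block triangular with isometric diagonal blocks. On a good trajectory this gives
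$$\|\operatorname{Ad}(h_k)|_{\mathfrak e}\|\le C(k+1)^{\dim\mathfrak g}e^{-c\sqrt k}.$$
The right side is summable, so $x$ stays in a fixed compact subset of $E$.

Write likewise $g_n'=x'h_n'$. In $L$ we have $y=x'(h_n'h_n^{-1})x^{-1}$. The middle factor is bounded, because $y\in KN$ and $M\cong L/E$. This proves (3).

By (B), the image of $Z_n$ in $G/N$ has length at most $\sqrt n\log n$, except with a probability that decays faster than any power. Partition this ball into at most $C(\sqrt n\log n)^D$ Borel sets $Y$ with $YY^{-1}\subset KN/N$.

For independent trajectories, $Z_n'Z_n^{-1}$ has the law of $Z_{2n}$. By (3), the Cauchy–Schwarz inequality and Lemma 5(b),
$$\mathbb P(Z_{2n}\in K')\ge\sum_Y\mathbb P(\text{good},\ Z_nN\in Y)^2\ge\frac{c\,n^{-p(\mathcal O)-\varepsilon}}{(\sqrt n\log n)^D}.$$
Let $\varepsilon\to0$ and let $\mathcal O$ increase to $\mathcal C$. □

## 6. Random walks on sol($\mathbb K$) and its relatives

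Let $\mathbb K$ be a non-archimedean local field. The group $\mathrm{sol}(\mathbb K)$ is unimodular of exponential growth, and its return probability is of type $\exp(-n^{1/3})$ [9]. So the exponent $1/3$ in (iii) is optimal.

Now let the two diagonal entries vary independently. Take $G=\mathbb K^2\rtimes\mathbb Z^2$, where the $i$-th generator multiplies the $i$-th coordinate by a uniformizer. Every element of the open positive quadrant compacts $\mathbb K^2$, and by the proofs of Propositions 5 and 6 this quadrant is $\mathcal C$. Here $D=2$. If $\varrho\in(-1,1)$ is the correlation of the two coordinates of the projected step, then
$$\phi(n)=n^{-1-\pi/\arccos(-\varrho)+o(1)}.$$
Every exponent in $(2,\infty)$ occurs on this single group. As for Lie groups [19], polynomial decay is stable under a change of measure, while its exponent need not be.

Theorem 1 also applies to graphs. Let $G$ be a closed, amenable, transitive group of automorphisms of a connected locally finite graph, with modular function $\Delta$ and base vertex $o$. The density proportional to $\Delta(g)^{-1/2}1_{\{d(o,go)\le1\}}$ defines a symmetric measure. Take for $K$ the stabilizer of $o$.

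Consider the walk on the graph that moves to a uniform vertex at distance at most $1$. The factors $\Delta^{-1/2}$ cancel along closed paths, and amenability gives $\phi(n)^{1/n}\to1$. So this walk satisfies $p_n(o,o)=\rho^n\phi(n)$, where $\rho$ is its spectral radius. The correction to $\rho^n$ is therefore polynomial exactly when $G$ is of class NC, and its exponent is then $D/2+p$.

## 7. Conclusions and perspectives

Polynomial decay is characterized on all second countable, compactly generated, locally compact groups by one algebraic condition. Its exponent depends on the measure only through a covariance matrix.

The exception in (iii) remains. Removing it would prove that every finitely generated group which is not virtually nilpotent has $\phi(n)\le Ce^{-cn^{1/3}}$. This is a heat kernel form of Grigorchuk's gap conjecture; see [2] for recent work on the growth form. We have also not determined the factor $n^{o(1)}$ in (i), nor treated measures with only a second moment, which [9] allows in the unimodular case.
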